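\documentclass[10pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{prethm}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}

\begin{document}

\title[Uniform Hyperbolicity of Cyclic Splitting Complexes]{Uniform Hyperbolicity of the Cyclic Splitting Complex of a Finitely Generated Group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the complex of splittings over virtually cyclic subgroups of a finitely generated group $G$. We show that it is $\delta$-hyperbolic for one universal $\delta$ whenever $G$ contains $F_2$ and is not virtually a closed surface group, and we prove a version relative to any collection of subgroups. For torsion-free groups we settle all cases: the complex, when connected, fails to be hyperbolic exactly for the groups $BS(1,n)$ with $n$ divisible by three distinct primes.
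\end{abstract}

\maketitle

\section{Introduction}

The splittings of a closed surface group over $\Z$ correspond to simple closed curves, and two of them have a common refinement when the curves are disjoint. So the following theorem of \cite{MM} can be read as a statement about cyclic splittings.

\begin{prethm}[Masur-Minsky]
The curve complex of a closed orientable surface of genus at least two is hyperbolic.
\end{prethm}

The constant is now known to be independent of the surface \cite{Aougab,Bowditch,CRS,HPW}, also in the non-orientable case \cite{Kuno}.

For the free group $F_n$, hyperbolicity was proved for the free factor complex by Bestvina and Feighn \cite{BF}, and for the free splitting complex by Handel and Mosher \cite{HM}; see also \cite{HH}. Starting from the latter result and a criterion of Kapovich and Rafi \cite{KR}, Mann \cite{Mann} proved the following.

\begin{prethm}[Mann]
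The cyclic splitting complex of $F_n$ is hyperbolic.
\end{prethm}

Horbez \cite{Horbez} extended this to the splittings of a free product $G_1\ast\dots\ast G_k\ast F_n$ in which the groups $G_i$ are elliptic. See \cite{HMrel} for the relative free splitting and free factor complexes. In these results the constant depends on $k$ and $n$.

\subsection*{The Cyclic Splitting Complex of a Group}
Let $G$ be a finitely generated group and $\cH$ any collection of subgroups. A \emph{splitting} of $(G,\cH)$ is an action of $G$ on a simplicial tree, without inversions or a global fixed point, such that there is one orbit of edges, the edge stabilizers are virtually cyclic (possibly finite), and each member of $\cH$ fixes a vertex. Equivariantly isomorphic splittings are identified. Two splittings are \emph{compatible} if some $G$-tree collapses onto both.

The \emph{cyclic splitting complex} $FZ(G,\cH)$ has the splittings as vertices, with an edge between any two distinct compatible ones. We use only its $1$-skeleton, with the path metric $d$, and we write $FZ(G)$ when $\cH$ is empty. The graph $FZ(F_n)$ is the one called $C_n$ in \cite{Mann}, where it is shown to be quasi-isometric to $FZ_n$ with constants independent of $n$.

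Call $(G,\cH)$ \emph{Fuchsian} if it has no splitting over a finite group, and $G$ acts properly and cocompactly on a simply connected surface so that each member of $\cH$ is finite or preserves a boundary component. This is the setting of the curve complex of a compact $2$-orbifold. For empty $\cH$ it forces $G$ to be virtually a closed surface group.

\begin{thm}\label{main}
There is a constant $\delta$ with the following property. Let $G$ be a finitely generated group containing a free group of rank two, and let $\cH$ be a collection of subgroups such that $(G,\cH)$ is not Fuchsian. Then $FZ(G,\cH)$ is either empty or connected and $\delta$-hyperbolic.
\end{thm}

We assume neither finite presentability nor accessibility, and $G$ may have torsion and Baumslag-Solitar subgroups. For $G=F_n$ we obtain Mann's theorem with a constant independent of $n$. One might hope that the complex is hyperbolic for every group. This is false, and without torsion we can list the exceptions.

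\begin{thm}\label{tf}
There is a constant $\delta$ such that for every finitely generated torsion-free group $G$ with $FZ(G)$ non-empty, one of the following holds.
\begin{enumerate}
\item $FZ(G)$ is connected and $\delta$-hyperbolic.
\item $G$ is $\Z^2$ or the Klein bottle group, and $FZ(G)$ has no edges.
\item $G=BS(1,n)$, where $n$ has $r\geq 3$ distinct prime factors, and $FZ(G)$ is quasi-isometric to $\R^{r-1}$.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{main} does not use the hyperbolicity of the free splitting complex. We join two splittings by a path of \emph{bicorns}, built in Guirardel's core \cite{Guirardel}. These are modelled on Hatcher's sphere surgery \cite{Hatcher}, on the unicorn arcs of Hensel, Przytycki and Webb \cite{HPW}, and on the bicorn curves of Przytycki and Sisto \cite{PS}. Clay, Qing and Rafi \cite{CQR} had already described surgery paths in terms of the core.

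The main step is to show that triangles of bicorn paths are thin. The argument for surfaces breaks down because a third splitting can cross both halves of a bicorn at once, as happens when three spheres have a triple point. We show that if this happens persistently, then a certain subgroup fixes an end of a tree. This produces a short cut in the complex unless the subgroup is all of $G$, which is what goes wrong for $BS(1,n)$.

\section{A Hyperbolicity Criterion for Graphs}

We use the following form of the ``guessing geodesics'' criterion \cite[Proposition 3.1]{Bowditch}.

\begin{thm}[Bowditch]\label{crit}
For every $h\geq 0$ there is $\delta$ with the following property. Suppose that to each pair of vertices $x,y$ of a graph is assigned a connected subgraph $\cL(x,y)$ containing them, and that
\begin{enumerate}
\item $\cL(x,y)$ lies in the $h$-neighborhood of $\cL(x,z)\cup\cL(z,y)$ for all $x,y,z$;
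\item $\cL(x,y)$ has diameter at most $h$ whenever $d(x,y)\leq 1$.
\end{enumerate}
Then the graph is $\delta$-hyperbolic.
\end{thm}

\section{Splittings and Their Cores}

Until Section \ref{other}, $G$ is finitely generated and contains $F_2$. A group which acts on a tree with virtually cyclic edge stabilizers, and which fixes an end or preserves a line without fixing a point, contains no $F_2$. So all splittings are \emph{irreducible}: $G$ fixes no end and preserves no line.

A \emph{side} of an edge of a tree is a component of the complement of its midpoint. The side opposite to $A$ is written $A^c$. Given sides $A$ in a $G$-tree $S$ and $B$ in a $G$-tree $T$, the \emph{quadrant} $A\times B$ is \emph{heavy} if it contains a sequence of points of one $G$-orbit tending to infinity in both coordinates. This does not depend on the orbit. The \emph{core} $C(S,T)$ is the subcomplex of $S\times T$ spanned by the vertices which lie only in heavy quadrants. We need the following facts from \cite{Guirardel}.

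\begin{thm}[Guirardel]\label{core}
Let $S$ and $T$ be minimal irreducible simplicial $G$-trees with finitely generated edge stabilizers and no common non-trivial collapse. Then $C(S,T)$ is a $G$-invariant CAT(0) square complex with finitely many orbits of squares. Its fibers over the points of $S$ and of $T$ are non-empty and connected. It has no squares if and only if $S$ and $T$ are compatible.
\end{thm}

This applies to any two distinct splittings. The hyperplanes of $C=C(S,T)$ correspond to the edges of $S$ and of $T$. We identify a side with the corresponding halfspace of vertices of $C$. Thus $A\cap B\neq\emptyset$ exactly when $A\times B$ is heavy.

Edges $e\subset S$ and $f\subset T$ \emph{cross} if $(e,f)$ is a square of $C$, that is, if all four of their quadrants are heavy. The fiber over the midpoint of $e$ is a subtree $T_e\subset T$, the \emph{slice} of $e$. Its edges are those crossing $e$, and they form finitely many $G_e$-orbits. The slice $S_f$ is defined likewise. A subgroup which is elliptic in $S$ and in $T$ preserves a fiber, and so fixes a vertex of $C$.

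\subsection*{Comparing sides of different trees}
Call a subset of $G$ \emph{small} if it is covered by finitely many cosets of virtually cyclic subgroups. Let $\fB$ be the Boolean algebra of subsets of $G$ modulo small sets. A side $A$ in a splitting with base vertex $p$ has a \emph{class} $[A]=\{g: gp\in A\}\in\fB$. Moving $p$ changes this set by finitely many cosets of an edge stabilizer, so $[A]$ is well defined.

\begin{lemma}\label{classes}
Every side has non-zero class. If $A$ and $B$ are sides in distinct splittings, then $A\cap B\neq\emptyset$ in the core if and only if $[A]\cap[B]\neq0$. Moreover $[A]\neq[B]$.
\end{lemma}

\begin{proof}
By Neumann's lemma \cite{Neumann}, $G$ is not a finite union of cosets of subgroups of infinite index. So given a small set $\bigcup_{i=1}^k E_ig_i$, there are $h_0,\dots,h_k$ such that for $p<q$ the element $h_p^{-1}h_q$ lies in no $g_i^{-1}E_ig_i$. No left translate of $\{h_0,\dots,h_k\}$ fits in the small set. Hence a set containing arbitrarily large balls is not small.

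This applies to the set defined by a side, and to the set defined by a heavy quadrant. If the quadrant is not heavy, then with a base vertex in the core its set is empty. Finally, $[A]=[B]$ would make $A\cap B^c$ and $A^c\cap B$ both empty, which would disconnect the core.
\end{proof}

Two elements $A,B$ of a Boolean algebra \emph{cross} if $A\cap B$, $A\cap B^c$, $A^c\cap B$ and $A^c\cap B^c$ are all non-zero. Otherwise they are \emph{nested}. Two splittings are therefore compatible exactly when the classes of their sides are all nested. We say that an edge $x$ \emph{lies in} a side $A$ of another splitting if $[X]\subset[A]$ for a side $X$ of $x$. If $x$ does not cross the edge bounding $A$, then it lies in exactly one of $A$ and $A^c$. For edges of the same tree, ``lies in'' has its usual meaning.

\begin{lemma}\label{corner}
Suppose $A,B\in\fB$ cross, and $W$ crosses $A\cap B$ but not $A$. Then $W$ or $W^c$ is contained in $A$, and $W$ crosses $B$.
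\end{lemma}

\begin{proof}
Both $W$ and $W^c$ meet $A$, so one of them, say $W$, is contained in $A$. If $W$ did not cross $B$, then likewise $W\subset B$ or $W^c\subset B$. The first gives $W\subset A\cap B$, and the second gives $A^c\cap B^c=0$. Both are impossible.
\end{proof}

\subsection*{Blocks}
In a CAT(0) square complex $X$, say that two hyperplanes are in the same \emph{block} if they are joined by a chain of crossing hyperplanes. We also view a block as the union of the edges and squares that its hyperplanes pass through. The next construction is a simple case of the regular neighborhoods of \cite{SS}.

\begin{lemma}\label{block}
Let $G$ act on $X$, fixing no vertex and preserving no block. Suppose that each member of $\cH$ fixes a vertex, and that $G_p\cap G_\Lambda$ is virtually cyclic for each vertex $p$ of each block $\Lambda$. Then there are a splitting $Y$, with edge stabilizers of the form $G_p\cap G_\Lambda$, and an equivariant map $V(X)\to V(Y)$ such that the preimage of each side is nested with every halfspace of $X$.
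\end{lemma}

\begin{proof}
Form the bipartite graph in which each block is joined to its vertices. Blocks are connected and meet only in vertices, and $X$ is simply connected, so this graph is a tree. Given an edge of the tree and a block $\Lambda$, the vertices of $X$ on the side away from $\Lambda$ can be joined in $X$ without using edges of $\Lambda$. So they lie on one side of each hyperplane of $\Lambda$. As $G$ fixes no vertex of the tree, there is a minimal invariant subtree. Keep one orbit of its edges and collapse all other edges.
\end{proof}

\section{Bicorn Paths}\label{bicorns}

In this section and the next, $\cX$ is either the set of all splittings of $(G,\cH)$ over finite groups, or the set of all splittings of $(G,\cH)$. \emph{We assume that all slices in the core of two distinct members of $\cX$ are finite.} In the first case this is automatic.

Let edges $e$ and $f$ of members of $\cX$ cross. A side $B$ of $f$ is a \emph{disc for $e$} if $G_e$ fixes a vertex outside $B$. Since $G_e$ preserves a finite slice, it fixes some vertex. So at least one side of $f$ is a disc for $e$.

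\begin{lemma}\label{disc}
Let $B$ and $B'$ be sides of edges which cross $e$.
\begin{enumerate}
\item If $B$ is not a disc for $e$, then there is $g\in G_e$ such that $gB^c\subset B$ and $gB^c$ is a disc for $e$.
\item If $B$ is a disc for $e$ and $B'\subset B$, in one tree or in the core of two splittings, then $B'$ is a disc for $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f$ bound $B$, and let $\rho\in B$ be fixed by $G_e$. Some $g\in G_e$ moves $f$. The edges $f$ and $gf$ are equidistant from $\rho$, so $gB^c$ is disjoint from $B^c$. It does not contain $\rho$.

(2) Otherwise $B'\cup gB'$ contains all vertices for some $g\in G_e$, by (1). Then so does $B\cup gB$, which is impossible since $G_e$ fixes a vertex outside $B$.
\end{proof}

Let $S,T\in\cX$ be incompatible, with core $C$. A \emph{rooting} is an equivariant choice of vertices $\rho_e\in T_e$ and $\rho_f\in S_f$, for all edges $e\subset S$ and $f\subset T$. For a square $\sigma=(e,f)$, let $A_\sigma$ be the side of $e$ not containing $\rho_f$, and let $B_\sigma$ be the side of $f$ not containing $\rho_e$. The \emph{corner} of $\sigma$ is
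$$Z_\sigma=A_\sigma\cap B_\sigma\subset V(C).$$
For a given square, any choice of a disc $A$ for $f$ and a disc $B$ for $e$ arises from some rooting. We call $Z_\sigma$ and $Z_\sigma^c$ the \emph{sides} of $\sigma$.

Write $\tau\leq_S\sigma$ if the two squares have the same $S$-edge and $B_\tau\subset B_\sigma$. Write $\tau\leq_T\sigma$ if they have the same $T$-edge and $A_\tau\subset A_\sigma$. In each order, the squares above a given one form a finite chain. Since $G$ preserves distances to the roots, both orders induce partial orders on the finite set of orbits of squares.

A set of vertices \emph{cuts} a subcomplex if it contains some but not all of its vertices. Note that $Z_\sigma$ cuts a square $\tau$ exactly when $\tau\leq_S\sigma$ or $\tau\leq_T\sigma$.

\begin{lemma}\label{cross}
If $Z_\sigma$ and $Z_{\sigma'}$ cross as subsets of $V(C)$, then after possibly exchanging $\sigma$ and $\sigma'$ there is a square $\tau$ with $\tau<_S\sigma$ and $\tau<_T\sigma'$.
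\end{lemma}

\begin{proof}
Write $\sigma=(e,f)$ and $\sigma'=(e',f')$, with corners $Z=A\cap B$ and $Z'=A'\cap B'$. Then $A$ meets $A'$ and $B$ meets $B'$. Since $Z\not\subset Z'$, either $e'$ lies in $A$ or $f'$ lies in $B$. Similarly, either $e$ lies in $A'$ or $f$ lies in $B'$.

If $e'$ lies in $A$ and $e$ lies in $A'$, then $A\cup A'=S$. This forces $f\neq f'$, as $\rho_f$ would otherwise be outside $A\cup A'$. So $f'$ lies in $B$ or $f$ lies in $B'$. The same argument applies with $S$ and $T$ exchanged. In all cases we may therefore assume that $f'$ lies in $B$ and $e$ lies in $A'$. It remains to show that $\tau=(e,f')$ is a square.

Let $A''\subset A'$ be a side of $e$, and let $B''\subset B$ be a side of $f'$. The complement of $A''$ contains $A'^c$, and that of $B''$ contains $B^c$. So only the quadrant $A''\cap B''$ could be empty. If $(A'',B'')$ is $(A,B')$, $(A,B'^c)$ or $(A^c,B')$, then this quadrant contains $Z\cap Z'$, $Z\setminus Z'$ or $Z'\setminus Z$ respectively.

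If it is $(A^c,B'^c)$, then $A\cup A'=S$ and $B\cup B'=T$, so the situation is symmetric in $\sigma$ and $\sigma'$. Here
$$(Z\cup Z')^c=(A^c\cap B'^c)\cup(A'^c\cap B^c),$$
and by symmetry we may assume that the first set on the right is non-empty.
\end{proof}

A square $\sigma$ is a \emph{bicorn} if there are no $\tau$ and $g\in G$ with $\tau<_S\sigma$ and $g\tau<_T\sigma$. By Lemma \ref{cross}, the translates of $Z_\sigma$ are then pairwise nested. Only finitely many of them cut a given edge of $C$. They therefore have a dual tree $Y_\sigma$, with an equivariant map $V(C)\to V(Y_\sigma)$ under which the sides pull back to the sides of the translates of $\sigma$.

The edge stabilizers of $Y_\sigma$ are the conjugates of $G_e\cap G_f$, where $\sigma=(e,f)$. The members of $\cH$ are elliptic, since they fix vertices of $C$. There is no global fixed point, since $[A_\sigma]\cap[B_\sigma]$ is neither $0$ nor $1$. Thus $Y_\sigma\in\cX$.

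Let $L(S,T)$ be the subgraph of $FZ(G,\cH)$ spanned by $S$, $T$ and the splittings $Y_\sigma$, for all bicorns of all rootings. If $S$ and $T$ are compatible or equal, let it be spanned by $S$ and $T$.

\begin{lemma}\label{convex}
A splitting compatible with $S$ and $T$ is compatible with every vertex of $L(S,T)$. If $\sigma$ is $\leq_T$-minimal, then it is a bicorn and $Y_\sigma$ is compatible with $S$. The same holds with $S$ and $T$ exchanged.
\end{lemma}

\begin{proof}
By Lemma \ref{corner}, a side whose class crosses $[A_\sigma]\cap[B_\sigma]$ crosses $[A_\sigma]$ or $[B_\sigma]$. If it is a side of an edge $e'\subset S$, then $e'$ lies in $A_\sigma$ and crosses the $T$-edge $f$ of $\sigma$. This gives $(e',f)<_T\sigma$.
\end{proof}

Fix a rooting and a bicorn $\sigma_0$. List the orbits of squares as $Q_1,\dots,Q_N$, in an order extending $\leq_T$ and starting with the orbits of the squares $\tau\leq_T\sigma_0$. Let $M_s$ be the set of squares which are $\leq_S$-minimal in $Q_1\cup\dots\cup Q_s$.

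\begin{lemma}\label{path}
The squares of $M_s\cup M_{s+1}$ are bicorns with pairwise nested corners, and $\sigma_0\in M_{s_0}$ for some $s_0$. The splittings defined by $M_1$ are compatible with $S$, and those defined by $M_N$ are compatible with $T$. In particular, $L(S,T)$ is connected.
\end{lemma}

\begin{proof}
Let $\sigma,\sigma'\in M_s\cup M_{s+1}$. Any $\tau<_T\sigma'$ belongs to $Q_1\cup\dots\cup Q_s$, so $\tau<_S\sigma$ is impossible. The first claim follows from this and Lemma \ref{cross}. Take $Q_{s_0}=G\sigma_0$. Then $\sigma_0\in M_{s_0}$ because it is a bicorn. The rest follows from Lemma \ref{convex}.
\end{proof}

The next lemma converts distance into depth of nesting. In it we identify sides with their classes.

\begin{lemma}\label{descent}
Let $T_0,Y_1,\dots,Y_m\in\cX$, with $d(Y_k,Y_{k+1})\leq1$ and $d(T_0,Y_k)\geq k+1$ for all $k$. Let $W_0$ be a side in $T_0$. Let $Z_0\supset W_0$ be either $1$ or a side in a splitting compatible with $Y_1$. Then there are sides $Z_k$ in $Y_k$ such that, in $\fB$,
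$$Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_m,$$
and $Z_k$ crosses $W_0$ for every $k\geq1$.
\end{lemma}

\begin{proof}
Along with $Z_k$ we construct $T_k\in\cX$, with $d(T_0,T_k)\leq k$, and a side $W_k\subset Z_k$ in $T_k$. Suppose this is done for $k-1$, and let $z$ be the edge bounding $W_{k-1}$.

The splittings $T_{k-1}$ and $Y_k$ are incompatible. In the slice of an edge $y\subset Y_k$, choose a vertex fixed by $G_y$ and an edge farthest from it. After translating, this edge is $z$. So $z$ has a side $A$ which is a disc for $y$ and contains no other edge crossing $y$.

The sides of $y$ cross $W_{k-1}\subset Z_{k-1}$ and are nested with $Z_{k-1}$. So one of them, $Z_k$, is properly contained in $Z_{k-1}$. By Lemma \ref{disc}(1), after replacing $y$ by a $G_z$-translate and $Z_k$ by a smaller side, we may assume that $Z_k$ is a disc for $z$. This replacement preserves the property of $A$.

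Now $W_k=A\cap Z_k$ is the corner of a square which is minimal in one of the two orders. By Lemma \ref{convex}, it is a side in a splitting $T_k\in\cX$ compatible with $T_{k-1}$. This completes the construction.

Finally, suppose that $Z_k$ crosses $W_j$, where $1\leq j<k$. The set $W_j$ is the intersection of $Z_j$ with $W_{j-1}$ or its complement, and $Z_k\subset Z_j$. By Lemma \ref{corner}, $Z_k$ crosses $W_{j-1}$. Starting from $j=k-1$, we find that $Z_k$ crosses $W_0$.
\end{proof}

\section{Triangles of Bicorn Paths}

\begin{prop}\label{thin}
For $R,S,T\in\cX$, every vertex of $L(S,T)$ is within distance $23$ of $L(S,R)\cup L(R,T)$.
\end{prop}

\begin{proof}
We may assume that $R,S,T$ are distinct and that $S,T$ are incompatible. Let $C=C(S,T)$. Suppose that, for some rooting and some bicorn $\sigma_0$,
\begin{equation}\label{far}
d\bigl(Y_{\sigma_0},\,L(S,R)\cup L(R,T)\bigr)\geq24 .
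\end{equation}
We derive a contradiction in five steps.

\subsubsection*{Step 1: two systems of bicorns}
A \emph{marked splitting} is a member $Y$ of $\cX$ together with an equivariant map $V(C)\to V(Y)$. We regard its sides as subsets of $V(C)$. Two marked splittings are \emph{adjacent} if all their sides are nested as subsets of $V(C)$. Let $d_C$ be the resulting path metric, so that $d\leq d_C$. Each bicorn defines a marked splitting, which we denote by the same letter.

Take the sets $M_s$ of Lemma \ref{path}. By \eqref{far}, there is a first $s>s_0$ such that $M_s$ contains a square at $d_C$-distance at least $5$ from $\sigma_0$. Put $\cV=M_s$, and
$$D^-=\{\tau:\tau\leq_Sg\sigma_0\text{ for some }g\in G\},\qquad
D^+=\{\tau:\tau\leq_Tv\text{ for some }v\in\cV\}.$$
Let $\cU$ be the set of squares which are $\leq_T$-minimal in $D^-$. It contains $\sigma_0$. As in Lemma \ref{path}, it consists of bicorns with pairwise nested corners. Hence
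\begin{equation}\label{window}
d_C(\sigma_0,u)\leq1,\quad d_C(\sigma_0,v)\leq5,\quad d_C(u,v)\geq3\qquad(u\in\cU,\ v\in\cV).
\end{equation}

Let $K=D^-\cap D^+$. It is non-empty, since some square of $\cV$ is $\leq_S\sigma_0$. For each $\tau\in K$ there are $u\in\cU\cap K$ and $v\in\cV\cap K$ with $u\leq_T\tau$ and $v\leq_S\tau$. No square of $D^+$ is $<_S$ a square of $\cV$.

For $\tau\in K$, draw an arrow $\tau\to\tau'$ if $\tau'$ is the first square of $K$ strictly above $\tau$ in one of the two orders. Each square has finitely many incoming and outgoing arrows. Paths in $K$ will always follow arrows. A \emph{ray} is an infinite path which visits each square only finitely often.

A square $\tau$ is \emph{on} $v\in\cV$ if $\tau\leq_Tv$, and a path \emph{meets} $v$ if it contains such a square. The squares of $D^+$ cut by $Z_v$ are exactly those on $v$. No square is on two distinct translates of $v$. We claim:
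\begin{itemize}
\item[(a)] A path which does not meet $v$ stays in one side of $v$.
\end{itemize}
Indeed, consider an arrow $\tau\to\tau'$ of the path, and a square $\tau''$ strictly between them in the relevant order. For a $\leq_T$-arrow we have $\tau''\in D^+$, and if $\tau''$ were on $v$ then $\tau$ would be too. For a $\leq_S$-arrow we have $\tau''\in D^-\setminus D^+$, so $\tau''$ is not on $v$, while $\tau''\leq_Sv$ would give $\tau<_Sv$. So $Z_v$ cuts no square of the strip from $\tau$ to $\tau'$.

\subsubsection*{Step 2: the third splitting}
Fix an edge $x$ of $R$, and let $\cS$ be the set of sides in $S$ and $T$ in which $x$ lies. By Lemma \ref{classes}, the members of $\cS$ meet pairwise. Each contains the slice of $x$ in its tree, so only finitely many omit a given vertex of $C$. By the Helly property of CAT(0) cube complexes, their intersection spans a non-empty convex subcomplex $P\subset C$. For the same reason, $P$ meets every halfspace which meets all members of $\cS$. So the hyperplanes of $P$ are the edges crossing $x$, and $P$ is finite. We have:
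\begin{itemize}
\item[(b)] Let $Z$ be a side of a square. If $[Z]$ meets the classes of both sides of $x$, then $Z$ meets $P$.
\end{itemize}
If $Z=A\cap B$, then $x$ lies in neither $A^c$ nor $B^c$. So $A$, $B$ and $P$ meet pairwise, and hence have a common vertex. If $Z=(A\cap B)^c$ misses $P$, then $x$ lies in $A$ and in $B$. Since $A^c$ meets $B^c$, the same side of $x$ is contained in both, and its class misses $[Z]$.

Call $w=(e,f)\in\cU\cup\cV$ \emph{closed} if $Z_w$ cuts $P$ but $w$ is not a square of $P$. Equivalently, either $f$ crosses $x$ and $P\subset A_w$, or $e$ crosses $x$ and $P\subset B_w$. Each side of $w$ then meets $P$ in the same set as a side of $f$ (in the first case) or of $e$ (in the second). We call this side of $f$ or $e$ its \emph{trace}. There are finitely many closed squares.

Suppose that there is a closed square. Among the sides of closed squares whose trace is a disc for $x$, choose $Z_0$ with $Z_0\cap P$ minimal, and subject to this with $Z_0$ minimal. Let $Z$ be a side of a closed square with $Z\cap P\subset Z_0\cap P$. By the Helly property, its trace is contained in the trace of $Z_0$. So its trace is a disc for $x$, by Lemma \ref{disc}(2). Therefore:
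\begin{itemize}
\item[(c)] No side $Z$ of a closed square satisfies $Z\cap P\subsetneq Z_0\cap P$ or $Z\subsetneq Z_0$.
\end{itemize}

Say $Z_0$ is a side of $w=(e,f)$ and its trace $B_0$ is a side of $f$. The other case is the same with $S$ and $T$ exchanged. Let $X$ be the side of $x$ with $[X]\subset[A_w]$. It is a disc for $f$ by Lemma \ref{disc}(2). Choose a rooting of $(R,T)$ for which the square $(x,f)$ has corner $X\cap B_0$.

This square is a bicorn. Otherwise there would be an edge $f'$ lying in $B_0$ and crossing $x$, and $g\in G$ such that $gf'=f$ and $gx$ lies in $X$. Then $x$ would lie in $g^{-1}A_w$. So $g^{-1}w$ would be closed, with a side whose trace is properly contained in $B_0$, contrary to (c).

Let $T_0\in L(R,T)$ be the splitting defined by this bicorn. It has a side of class
$$W_0=[X]\cap[B_0]=[X]\cap[Z_0].$$
If there is no closed square, put $T_0=R$, $Z_0=V(C)$ and $W_0=[X]$ for either side $X$ of $x$. In both cases $d(T_0,Y_{\sigma_0})\geq24$.

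\subsubsection*{Step 3: rays pass through bottlenecks}
We prove the following.
\begin{itemize}
\item[(d)] For $v\in\cV$ and $\tau\in K$, there are translates $v',v''$ of $v$, with sides $V'\supsetneq V''$, such that $\tau$ has no vertex in $V'$ and every ray from $\tau$ meets $v''$.
\end{itemize}
Choose $u\in\cU\cap K$ with $u\leq_T\tau$. By \eqref{window}, there is a sequence $Y_1,\dots,Y_m$ of consecutively adjacent marked splittings as follows. It starts next to $w$ (or at $\sigma_0$ if there is no closed square) and reaches $\sigma_0$ in at most five terms. It goes on to $v$, repeats $v$ twice more, returns to $\sigma_0$, and ends at $u$. We can take $m\leq18$, with all terms within distance $5$ of $\sigma_0$. Then $d(T_0,Y_k)\geq19\geq k+1$, so Lemma \ref{descent} applies.

Consecutive sides given by that lemma are nested in $V(C)$. Only one of their four quadrants has class zero, so the inclusions hold in $V(C)$ and not only in $\fB$. We obtain
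$$Z_0\supsetneq U\supsetneq N''\supsetneq N'\supsetneq N^\circ\supsetneq Z .$$
Here $U$ is a side of a translate of $\sigma_0$. The sets $N'',N',N^\circ$ are sides of translates $v'',v',v^\circ$ of $v$. The set $Z$ is a side of a translate of $u$, and $[Z]$ crosses $W_0$. Since (d) is invariant under $G$, we may translate $u$ and $\tau$ and assume that $Z$ is a side of $u$ itself.

As $[Z]\subset[Z_0]$ crosses $W_0$, it meets the classes of both sides of $x$. So $Z$ meets $P$ by (b). The set $Z^c$ also meets $P$: it contains $Z_0^c$ if there is a closed square, and otherwise (b) applies. By (c), $u$ is not closed. Hence $u$ is a square of $P$.

The square $u$ has a vertex in $Z\subset N^\circ$. If it were on $v'$, it would not be on $v^\circ$, and so it would lie in $N^\circ\subset N'$, which is absurd. So $u$ lies in $N'$. The path of $\leq_T$-arrows from $u$ to $\tau$ does not meet $v'$, since $u$ is not on $v'$. By (a), this path lies in $N'$. Let $V'$ and $V''$ be the complements of $N'$ and $N''$.

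Suppose that some ray from $\tau$ does not meet $v''$. Extend it backwards to $u$. By (a), the extended ray lies in $N''$. We show by induction that it lies in $P$, which is impossible since $P$ is finite.

Let $\tau_1\to\tau_2$ be an arrow of the ray, with $\tau_1$ in $P$ and $\tau_2$ not in $P$. Suppose first that $\tau_1<_S\tau_2$. Choose a translate $w'$ of $\sigma_0$ with $\tau_2\leq_Sw'$. The $T$-edge of $\tau_2$ does not cross $P$, so $P\subset B_{\tau_2}\subset B_{w'}$, and $w'$ is closed. Now $Z_{w'}$ cuts $\tau_1$, which lies in $U$, and $Z_{w'}$ is nested with $U$. So a side of $w'$ is contained in $U\subsetneq Z_0$, contradicting (c). If $\tau_1<_T\tau_2$, choose $w'\in\cV$ with $\tau_2\leq_Tw'$, and argue in the same way with $N''$ in place of $U$. This proves (d).

\subsubsection*{Step 4: rays determine an end}
In this step we assume that there is a ray $\pi$.

We first find $v\in\cV\cap K$ and a ray $\pi_v$ from $v$ which has no square on $v$ after the first. Insert in $\pi$ the squares skipped by its arrows, so that consecutive squares share an edge. Let $f$ be the $T$-edge of the first square. Since $S_f$ is finite, there is a last square $\tau_1$ of this sequence with $T$-edge $f$. The next step goes up in $\leq_S$, and from then on all $T$-edges lie in $B_{\tau_1}^c$.

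Let $\tau$ be the last square of $\pi$ at or before $\tau_1$, so that $\tau\leq_S\tau_1$. Choose $v\in\cV\cap K$ with $v\leq_S\tau$. Let $\pi_v$ go up from $v$ to $\tau$ and then follow $\pi$. After its first square, all its $T$-edges lie in $B_v^c$, as required.

Fix this $v$. For each translate $v_1$, choose a translate $\pi_{v_1}$ of $\pi_v$ starting at $v_1$. The \emph{exit ray} from a square on $v_1$ goes up to $v_1$ by $\leq_T$-arrows and then follows $\pi_{v_1}$. A ray \emph{ends in} a side if all but finitely many of its squares lie in it. By (a), each ray ends in exactly one side of each translate of $v$. Note also that if $v_1\neq v_2$ are translates, then the squares on $v_2$ all lie in one side of $v_1$, because the two corners are nested. We claim:
\begin{itemize}
\item[(e)] In the notation of (d), every ray from $\tau$ ends in $V'$.
\end{itemize}
Such a ray meets $v''$, and so it meets $v'$ earlier. At the first square on $v'$, switch to the exit ray. The new ray also meets $v''$. Hence $\pi_{v'}$ enters $V'$, and so it lies in $V'$ after its first square.

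Suppose that the original ray ends in the other side of $v'$, and let $\tau_2$ be its last square on $v'$. By (d) for $\tau_2$, its tail and the exit ray from $\tau_2$ both meet some translate $v^*$ whose corner does not cut $\tau_2$. Thus $v^*\neq v'$. But these two rays leave $v'$ on opposite sides and never return, while the squares on $v^*$ lie in one side of $v'$. This contradiction proves (e).

Now suppose that two rays, possibly equal, both meet a translate $v_1$ and both end in its side $V_1$. Take a square of the first ray on $v_1$. By (d) and (e), there is a side $W$ of a translate of $v$ which contains no vertex of this square, and in which the first ray and $\pi_{v_1}$ both end. The complement of $W$ meets both sides of $v_1$, so $W\subsetneq V_1$. The second ray gives a side $W'\subsetneq V_1$ in the same way.

Since $\pi_{v_1}$ ends in both $W$ and $W'$, one of them contains the other. Let $V_2$ be the larger. Both rays end in $V_2$. By (a) they both meet the corresponding translate, since both have a square with a vertex outside $V_1$. So we can repeat the argument.

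By (e), we can start this process with any two rays from one square $\tau$. They therefore end in all terms of an infinite descending sequence of sides in $Y_v$. This means that they converge to the same end $\xi(\tau)$ of $Y_v$. The function $\xi$ is defined on all squares from which a ray starts, and it is equivariant. If there is a path from $\tau$ to $\tau'$ and $\xi(\tau')$ is defined, then $\xi(\tau)=\xi(\tau')$.

\subsubsection*{Step 5: a short cut}
We choose $u\in\cU\cap K$ and $v\in\cV\cap K$ as follows.

If there is a ray, take $v$ from Step 4, and take any $u\leq_Tv$. Then $\xi(u)$ and $\xi(v)$ are defined.

If there is no ray, then each square can be reached from only finitely many squares. Otherwise there would be arbitrarily long simple paths, and K\"onig's lemma would give a ray, as there are finitely many orbits of squares. So there is a finite non-empty set $\Sigma\subset K$ which contains the origin of every arrow ending in it. Take $\Sigma$ minimal. Its translates are then equal or disjoint, and we can choose $u$ and $v$ in $\Sigma$.

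In both cases, the translates of $Z_u$ and $Z_v$ form a system of walls on $V(C)$ in which no three cross pairwise. Let $X$ be the dual CAT(0) square complex \cite{CN}. There are equivariant maps $V(C)\to V(X)\to V(Y_v)$. Since $d_C(u,v)>1$, every wall crosses another.

Suppose that the corners of translates $u'$ of $u$ and $v'$ of $v$ cross. Lemma \ref{cross} gives a square $\tau$ with $\tau<_Su'$ and $\tau<_Tv'$. (The other alternative would give a square of $D^+$ which is $<_Sv'$.) So $\tau\in K$, and there are paths from $\tau$ to $u'$ and to $v'$. Let $\Lambda$ be a block of $X$, and $p$ a vertex of $\Lambda$.

If there is a ray, then $\xi(u')=\xi(\tau)=\xi(v')$. So $\xi$ is constant on $\Lambda$, and $G_\Lambda$ fixes an end of $Y_v$. By irreducibility $G_\Lambda\neq G$. The group $G_p\cap G_\Lambda$ fixes a vertex and an end of $Y_v$, so it fixes an edge of $Y_v$.

If there is no ray, then $u'$ and $v'$ belong to the same translate of $\Sigma$, namely the one containing $\tau$. So $G_\Lambda$ preserves a translate of $\Sigma$, and a subgroup of finite index in $G_\Lambda$ fixes a square of $C$. Again $G_\Lambda\neq G$.

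In both cases Lemma \ref{block} gives a marked splitting, belonging to $\cX$, which is adjacent to both $u$ and $v$. Thus $d_C(u,v)\leq2$, contradicting \eqref{window}.
\end{proof}

\section{Unfolding and Surfaces}

To apply Proposition \ref{thin} we must deal with infinite slices. The first lemma is a version of the unfolding results of Swarup \cite{Swarup}, Wilton \cite{Wilton} and Touikan \cite{Touikan}. We give a proof in the form that we need.

\begin{lemma}\label{leaf}
Let $T$ be a splitting, or the minimal two-edge common refinement of two splittings. Let $R$ be a splitting which is not a collapse of $T$. Suppose that for some edge $x\subset R$, the slice $T_x$ has a terminal edge $e$ with $G_e\cap G_x$ finite. Then $(G,\cH)$ has a splitting over a finite group which is compatible with $T$.
\end{lemma}

\begin{proof}
Let $p$ be an endpoint of $e$ at which no other edge crosses $x$. The fiber $R_p$ of the core over $p$ contains the slices $R_{e'}$ of all edges $e'$ at $p$. Collapse the edges of $R_p$ outside the orbit $G_px$, and call the result $R'$. Let $\ell$ be the image of $R_e$. The translates $h\ell$, for $h\in G_p/G_e$, cover $R'$ and have no edges in common. The slice of an edge at $p$ outside $G_pe$ maps to a vertex.

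Let $\Theta$ be the bipartite $G_p$-tree in which each $h\ell$ is joined to its vertices. Equivariantly replace the vertex $p$ of $T$ by $\Theta$. Attach $he$ to $h\ell$, and attach each other edge at $p$ to the image of its slice. This gives a refinement $\widehat T$ of $T$. A member of $\cH$ which fixes $p$ also fixes a vertex of $R_p$, so $\cH$ is elliptic in $\widehat T$.

The edges of $\ell$ have finite stabilizers in the virtually cyclic group $G_e$. So at most one vertex of $\ell$ has an infinite stabilizer in $G_e$. Choose a side $X$ of $x$ not containing such a vertex, and let $A$ be the side of $e$ containing $p$. The quadrant $A\times X$ is heavy, so it contains a vertex of the core whose $T$-coordinate is not $p$. The halfspace $X$ is connected and meets $A^c$. It therefore meets the hyperplane of some edge $e'\neq e$ at $p$, and then $R_{e'}\subset X$.

The path in $\Theta$ from $\ell$ to the attaching point of $e'$ starts with an edge joining $\ell$ to a vertex $q$ on the side $X$. This edge has the finite stabilizer $G_e\cap G_q$. It separates $e$ from $e'$, so it lies in the minimal subtree of $\widehat T$. Collapse all other orbits of edges.
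\end{proof}

The next two lemmas are in the spirit of Rips and Sela \cite{RS} and of Fujiwara and Papasoglu \cite{FP}; see also \cite{Guirardel}.

\begin{lemma}\label{dichotomy}
Suppose that $(G,\cH)$ has no splitting over a finite group. For distinct splittings $S$ and $T$, one of the following holds.
\begin{enumerate}
\item All slices are finite, and crossing edges have commensurable stabilizers.
\item All slices are lines, and squares have finite stabilizers.
\end{enumerate}
The second case occurs exactly when the edge stabilizers of $S$ are not elliptic in $T$.
\end{lemma}

\begin{proof}
Let $e$ be an edge of $S$. If $G_e$ is elliptic in $T$, then it fixes a vertex of $T_e$, and $T_e$ is bounded. An edge of $T_e$ with finite stabilizer in $G_e$ would lead outwards to a terminal edge with finite stabilizer, contradicting Lemma \ref{leaf}. So $G_e\cap G_f$ is infinite for every $f$ crossing $e$, and hence has finite index in both $G_e$ and $G_f$. This gives (1).

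Otherwise $T_e$ contains the axis of $G_e$, lies within bounded distance of it, and has finite edge stabilizers. By Lemma \ref{leaf} it equals the axis. By the first paragraph with $S$ and $T$ exchanged, the edge stabilizers of $T$ are not elliptic in $S$. So the slices $S_f$ are lines too.
\end{proof}

In case (2) we call $S,T$ a \emph{hyperbolic pair}.

\begin{lemma}\label{surface}
Suppose that $(G,\cH)$ has no splitting over a finite group and is not Fuchsian. If $S,T$ is a hyperbolic pair, then $d(S,T)\leq2$.
\end{lemma}

\begin{proof}
Every edge of $C=C(S,T)$ lies in exactly two squares, so the components of links are circles and lines. Distinct components of the link of a vertex $p$ lie in distinct components of $C\setminus\{p\}$. So each block $\Lambda$ containing $p$ meets the link in exactly one component. The group $G_p\cap G_\Lambda$ acts on this component with finite edge stabilizers, and is therefore virtually cyclic. If $G$ preserves no block, Lemma \ref{block} gives a splitting compatible with $S$ and $T$.

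Otherwise $C$ is a single block, and all links are connected. Remove small open neighborhoods of the vertices whose link is a line. What remains is a simply connected surface on which $G$ acts properly and cocompactly. Each member of $\cH$ fixes a vertex of $C$, so it is finite or preserves a boundary component. Thus $(G,\cH)$ is Fuchsian, a contradiction.
\end{proof}

\section{Hyperbolicity of $FZ(G,\cH)$}

\begin{proof}[Proof of Theorem \ref{main}]
There are three cases.

\subsubsection*{Case 1: $(G,\cH)$ splits over a finite group}
Let $\cX$ be the set of splittings over finite groups. For any splitting $T$, let $\cX(T)$ be the set of members of $\cX$ compatible with $T$.

We claim that $\cX(T)\cap\cX(T')\neq\emptyset$ whenever $d(T,T')\leq1$. Let $\widehat T$ be the minimal common refinement of $T$ and $T'$, and take any $R\in\cX$. If $R$ is compatible with $\widehat T$, we are done. Otherwise the slices $\widehat T_x$ are finite trees with at least one edge, and Lemma \ref{leaf} applies.

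Let $\cL(T,T')$ be spanned by $T$, $T'$ and the graphs $L(S,S')$, for all $S\in\cX(T)$ and $S'\in\cX(T')$. It is connected by Lemma \ref{path}. Given a third splitting $T''$, apply Proposition \ref{thin} with some $R\in\cX(T'')$. This gives condition (1) of Theorem \ref{crit}.

If $d(T,T')\leq1$, apply the proposition with $R\in\cX(T)\cap\cX(T')$. By Lemma \ref{convex}, the vertices of $L(S,R)$ lie in $\cX(T)$, and those of $L(R,S')$ lie in $\cX(T')$. So every vertex of $\cL(T,T')$ is within distance $24$ of $T$ or $T'$. Thus Theorem \ref{crit} applies with $h=50$.

\subsubsection*{Case 2: there is no splitting over a finite group and no hyperbolic pair}
By Lemma \ref{dichotomy}, we may take for $\cX$ the set of all splittings. By Lemma \ref{path} and Proposition \ref{thin}, Theorem \ref{crit} applies to the graphs $L(S,T)$, again with $h=50$.

\subsubsection*{Case 3: there is no splitting over a finite group, and there is a hyperbolic pair $S,T$}
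Let $R$ be a splitting which is not compatible with $S$. If $R,S$ is a hyperbolic pair, then $d(R,S)\leq2$ by Lemma \ref{surface}. Otherwise, by Lemma \ref{dichotomy}, an edge stabilizer of $R$ is commensurable with one of $S$. Then $R,T$ is a hyperbolic pair, and so $d(R,S)\leq4$. Hence any two vertices of $FZ(G,\cH)$ are at distance at most $8$.
\end{proof}

\section{Other groups}\label{other}

We turn to the groups not covered by Theorem \ref{main}. The trees in the next proposition are related by the induction moves of Levitt \cite{Levitt} and of Clay and Forester \cite{CF}.

\begin{prop}\label{BS}
Let $|n|\geq2$ have $r$ distinct prime factors, and let $U\cong\Z^r$ be the group of positive units of $\Z[1/n]$. Then $FZ(BS(1,n))$ is the Cayley graph of $U/\langle|n|\rangle$ with respect to the positive divisors of $n$. It is quasi-isometric to $\R^{r-1}$. For $r\leq2$ it is hyperbolic with a constant independent of $n$.
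\end{prop}

\begin{proof}
Write $G=N\rtimes\langle t\rangle$, where $N=\Z[1/n]$ and $t$ acts as multiplication by $n$. Let $T$ be a non-trivial minimal $G$-tree with cyclic edge stabilizers. Each element of $N$ is conjugate to its $n$-th power, and so is elliptic. The group $N$ fixes no vertex, since it would then fix all of $T$. As an increasing union of elliptic subgroups, it fixes a unique end, which is preserved by $G$.

It follows that $t$ is hyperbolic, and that $T$ is the union of the $N$-translates of its axis. The stabilizers of the edges of the axis form a chain of cyclic subgroups of $N$. This chain has union $N$ and is invariant under multiplication by $n$. So its members have the form $u\Z$ with $u\in U$. The tree $T$ is recovered from the chain as a tree of cosets, and every such chain defines a tree.

Splittings therefore correspond to the chains $(n^ku\Z)_{k\in\Z}$, that is, to elements of $U/\langle|n|\rangle$. Trees with two orbits of edges correspond to inclusions $u\Z\supset u'\Z\supset nu\Z$, that is, to pairs $u,u'$ for which $u'/u$ is a positive divisor of $n$. This proves the first statement. The group $U/\langle|n|\rangle$ is abelian of rank $r-1$, which gives the second.

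If $r=1$, the graph is complete. If $|n|=p^aq^b$, define $\phi(p^iq^j)=i/a-j/b$ on $U/\langle|n|\rangle$. The generators satisfy $|\phi|\leq1$, and $\phi(p^a)=1$. An element with $|\phi|\leq1$ has a representative with $0\leq i<a$ and $-b\leq j\leq2b$, so it has word length at most $2$. Hence the word length always lies between $|\phi|$ and $|\phi|+2$. So the graph is quasi-isometric to $\R$ with uniform constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tf}]
Suppose first that $G$ contains $F_2$. By Theorem \ref{main} we may assume that $G$ is Fuchsian. Being torsion-free and freely indecomposable, it is then the fundamental group of a closed hyperbolic surface. Its cyclic splittings are dual to essential simple closed curves \cite[Theorem III.2.6]{MS}, where a one-sided curve is represented by the boundary of its M\"obius neighborhood. Compatibility corresponds to disjointness. So $FZ(G)$ is the curve graph, which is connected, and is $17$-hyperbolic by \cite{HPW,Kuno}.

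If $G$ does not contain $F_2$, then a splitting of $G$ is a line or has a fixed end. If it is a line, then $G$ is $\Z$, $\Z^2$ or the Klein bottle group. For these groups all minimal trees are lines, and the one-edge collapses of a given line coincide. So $FZ(G)$ has no edges, and for $G=\Z$ it is a point. Otherwise $G$ is a strictly ascending HNN extension of $\Z$. That is, $G=BS(1,n)$ with $|n|\geq2$, and Proposition \ref{BS} applies.
\end{proof}

\section*{Remark}

The constant in Theorem \ref{main} is the one given by Theorem \ref{crit} for $h=50$, and we have not tried to optimize it. Two classes fall outside Theorem \ref{main}: Fuchsian pairs, and groups without free subgroups of rank two. We have treated them only when $G$ is torsion-free and $\cH$ is empty. In particular, we make no claim about curve complexes of general $2$-orbifolds.

\end{document}
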